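\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zplus}{\mathbb{Z}^+}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The realization problem and the Kurosh problem]
{The realization problem for countably generated regular algebras\\ and the Kurosh problem}
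\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\it Realization Problem} seeks a description of the monoids $V(R)$ of finitely generated projective modules over von Neumann regular rings $R$. We solve it for countably generated algebras over an uncountable field: the monoids that occur are exactly the countable dimension monoids. The main point is that $V(R)$ is unperforated whenever $R$ remains regular under purely transcendental extensions of the base field. This is not explained by local finite-dimensionality. Indeed, over an arbitrary field, we realize every countable simple dimension monoid by an algebra on six generators which remains regular under all field extensions. We also show that every regular algebra of countable dimension is a corner of a finitely generated regular algebra, so that finitely generated regular algebras can have wild monoids. Finally, we draw the consequences for the Kurosh Problem. Over every field there are finitely generated, infinite-dimensional algebraic algebras which are simple and unit-regular. In particular, there are infinite, finitely generated, simple regular rings in which every element is periodic.
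\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Realization Problem}
For a ring $R$, let $V(R)$ be the commutative monoid formed by the isomorphism classes of finitely generated projective $R$-modules. When $R$ is (von Neumann) regular, $V(R)$ is a conical refinement monoid, and the \emph{Realization Problem} asks which such monoids arise, above all in the countable case; see \cite{Areal} for a survey. Positive answers, over an arbitrary field, are known for countable dimension monoids \cite{EHS, Ell, Gri}, for finitely generated conical refinement monoids \cite{ABP}, and for the larger class of countable super adaptable monoids \cite{ABCPV}. All of these monoids are tame in the sense of \cite{TW}.

Outside the tame class, the base field matters. Ara and Goodearl \cite{AG} showed that the wild monoid $\calM$ obtained by refining the relation $x+y=x+z$ is realized by a regular algebra over every countable field, and over no uncountable field. The obstruction, which goes back to Goodearl and Menal \cite{GM} (see \cite[Proposition 4.1]{Areal}), is that a large supply of scalars can force cancellation. It gives no information about monoids that are already cancellative.

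\subsection{Countably generated algebras}
Over a countable field, a countable monoid that is realizable at all is realizable by a countably generated algebra. We determine what countably generated algebras can realize over an uncountable field, such as $\C$.

\smallskip
\noindent (I) \emph{Over an uncountable field $K$, a monoid with order-unit is realized by a countably generated regular $K$-algebra if and only if it is a countable dimension monoid} (Theorem \ref{thm:countable}).
\smallskip

That these algebras are algebraic and unit-regular follows from the arguments of Amitsur \cite{Ami} and of \cite{GM}. What is new is that $V(R)$ is unperforated. In particular, $K_0(R)$ is torsion-free, and $P^n\cong Q^n$ implies $P\cong Q$ for finitely generated projective modules $P$ and $Q$. We prove this, over any field, for all algebras that remain regular under purely transcendental extensions (Theorem \ref{thm:unperf}). The idea is to replace an $n\times n$ matrix of maps by a single map with coefficients in a cyclic division algebra of degree $n$, and then to remove the coefficients by means of a valuation. This use of division algebras is borrowed from the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS1}.

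\subsection{Finitely generated algebras}
Countable dimension monoids are precisely the monoids of ultramatricial algebras. One might therefore expect the algebras in (I) to be locally finite-dimensional. They need not be.

\smallskip
\noindent (II) \emph{Over an arbitrary field $K$, every countable simple dimension monoid with order-unit is realized by a $K$-algebra $R$ on six generators such that $R\otimes_KF$ is regular for every field $F\supseteq K$} (Theorem \ref{thm:fg}).
\smallskip

Together, (I) and (II) determine the monoids of the finitely generated simple regular algebras over any uncountable field. The same construction gives the following.

\smallskip
\noindent (III) \emph{Every regular algebra of countable dimension is a corner of a regular algebra on six generators} (Theorem \ref{thm:corner}).
\smallskip

Thus, over a countable field, every realizable countable monoid with order-unit, $\calM$ for instance, is an o-ideal in the monoid of a finitely generated regular algebra. We do not settle the Realization Problem in its unrestricted form. By (I), any monoid other than a dimension monoid can be realized over an uncountable field only by algebras of uncountable dimension, and by (III), over a countable field the problem can be studied inside finitely generated algebras.

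\subsection{Connections with the Kurosh Problem}
Kurosh asked whether a finitely generated algebraic algebra must be finite-dimensional. Golod \cite{Gol} gave nil counterexamples over all fields, and Bell and Small \cite{BS} gave primitive ones; see \cite{Smo} for a survey of the versions of the problem for simple algebras and division algebras. A recent preprint \cite{OAI} announces a counterexample which is a countable division ring of characteristic zero, viewed as an algebra over its center. No division algebra can be a counterexample over a finite field or over an algebraically closed field. The algebras in (II) are simple and algebraic, and so they give a negative answer for simple algebras over \emph{every} field (Corollary \ref{cor:kurosh}). We know of no earlier infinite-dimensional, finitely generated regular algebra over a finite field or over $\C$.

These algebras are direct limits of surjections. Each step makes a family of matrices regular while keeping some free generators alive in a small corner, much as periodic quotients of large groups are obtained in \cite{OO}. The free generators are hidden behind a module built from a polynomial identity, where matrices of bounded size cannot detect them. As in \cite{Gol}, treating whole finite-dimensional families at once is what makes uncountable fields accessible.

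\section{Background and preliminaries}\label{sect:prelims}

\subsection{Commutative monoids}
Monoids are commutative and carry the algebraic preorder. We use the terms \emph{conical}, \emph{refinement monoid}, \emph{order-unit} and \emph{o-ideal} as in \cite[Section 2]{AG}. A monoid is \emph{unperforated} if $nx\le ny$ with $n\ge1$ implies $x\le y$. A nonzero conical monoid is \emph{simple} if all its nonzero elements are order-units. A \emph{dimension monoid} is a conical, cancellative, unperforated refinement monoid.

By \cite{EHS, Gri}, a countable dimension monoid with order-unit $(M,u)$ is the direct limit of a sequence of monoids with order-unit $((\Zplus)^{J_n},u_n)$, where the sets $J_n$ are finite. Hence it is realized by an ultramatricial algebra over any field \cite{Ell}. Here and below, $R$ \emph{realizes} $(M,u)$ if $(V(R),[R])\cong(M,u)$.

\subsection{Rings and fields}
Throughout, $K$ is a field and unadorned tensor products are over $K$. Rings and algebras are unital, projective modules are right modules, and $R_F:=R\otimes F$ for a field $F\supseteq K$. Our reference for regular rings is \cite{vnrr}. If $R$ is regular, then every homomorphism of finitely generated projective $R$-modules is the direct sum of an isomorphism and a zero map, $V(R)$ is a conical refinement monoid, and the ideals of $R$ correspond to the o-ideals of $V(R)$. Such an $R$ is unit-regular exactly when $V(R)$ is cancellative.

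Morphisms $a$ and $b$ in an additive category are \emph{associated} if $a=gbh$ for isomorphisms $g$ and $h$. Suppose that $a$ and $b$ are maps of finitely generated projective modules, and that $a\oplus 1$ is associated to $b$ for some identity map $1$. Then $a$ and $b$ have isomorphic cokernels, and $a$ is regular (that is, $a=aca$ for some $c$) if $b$ is.

\subsection{Pencils}
Put $X:=\{x_1,\dots,x_6\}$. A \emph{pencil} over a field $F\supseteq K$ is a tuple $\ell=(\ell_0,\dots,\ell_6)$ of linear maps $S\to T$ between finite-dimensional $F$-spaces. For a finite-dimensional left $K\langle X\rangle$-module $L$, on which $x_\nu$ acts as $L_\nu$, we write
$$\ell(L):=\ell_0\otimes1+\sum_{\nu=1}^6\ell_\nu\otimes L_\nu\colon S\otimes L\longrightarrow T\otimes L .$$
The \emph{noncommutative rank} $\rho(\ell)$ is the minimum of $\dim (S/S_0)+\dim T_0$ over all pairs of subspaces $S_0\subseteq S$, $T_0\subseteq T$ with $\ell_\nu S_0\subseteq T_0$ for $0\le\nu\le6$. Clearly $\rank\ell(L)\le\rho(\ell)\dim L$. We say that $L$ is \emph{optimal} for $\ell$ if equality holds. We need the following known theorem; see \cite{FR, IQS1, IQS2}.

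\begin{theorem}\label{thm:ncrank}
For every pencil $\ell$ there is some $d\ge1$ such that $\sum_{\nu=0}^6\ell_\nu\otimes Y_\nu$ has rank $\rho(\ell)d$, where $Y_0,\dots,Y_6$ are $d\times d$ matrices of independent commuting indeterminates.
\end{theorem}

\begin{corollary}\label{cor:optimal}
Every pencil over a field $F\supseteq K$ has an optimal $K\langle X\rangle$-module of dimension at least $7$.
\end{corollary}

\begin{proof}
After multiplying by $1\otimes Y_0^{-1}$, we see that some minor of size $\rho(\ell)d$ of $\ell_0\otimes1+\sum_{\nu\ge1}\ell_\nu\otimes Y_\nu$ is a nonzero polynomial over $F$. As $K[t]$ is infinite, we can specialize the entries of the $Y_\nu$ in $K[t]$ so that this minor becomes a nonzero element $p\in F[t]$. There are infinitely many monic irreducible polynomials over $K$, and they stay pairwise coprime over $F$. So some $q\in K[t]$ of degree at least $7$ is coprime to $p$ in $F[t]$. Then $L:=(K[t]/(q))^d$ is optimal.
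\end{proof}

\section{Generically regular algebras}\label{sect:generic}

In this section we prove (I). The cardinality of the field enters only through the first of the following properties.

\begin{definition}
A $K$-algebra $R$ is \emph{generically regular} if $R_{K(t_1,\dots,t_m)}$ is regular for all $m\ge0$. It is \emph{absolutely regular} if $R_F$ is regular for all fields $F\supseteq K$.
\end{definition}

We abbreviate $(t_1,\dots,t_m)$ to $\mathbf t$.

\begin{proposition}\label{prop:small}
If $K$ is infinite and $R$ is a regular $K$-algebra with $\dim_KR<|K|$, then $R$ is generically regular.
\end{proposition}

\begin{proof}
It suffices to show that each $a\in R\otimes K[\mathbf t]$ is regular in $R_{K(\mathbf t)}$. Fix a basis of $R$. For each subspace $W$ spanned by finitely many basis elements, let $Z_W$ be the set of those $\lambda\in K^m$ for which $a(\lambda)ba(\lambda)=a(\lambda)$ has a solution $b\in W$. There are fewer than $|K|$ sets $Z_W$, and they cover $K^m$. Since $K^m$ is not a union of fewer than $|K|$ hypersurfaces, some $Z_W$ is Zariski dense.

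The condition $aba=a$, with $b\in W\otimes K(\mathbf t)$, is a finite linear system with coefficients in $K[\mathbf t]$. If it had no solution, then the augmented matrix would have a nonzero minor of size greater than the rank of the coefficient matrix. That minor would vanish on $Z_W$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:special}
Let $R$ be a generically regular algebra over an infinite field $K$, and let $E:=K(\mathbf t)$.

{\rm (a)} Let $P$ and $Q$ be finitely generated projective $R$-modules, and let $a\in\Hom_R(P,Q)\otimes K[\mathbf t]$. If $a(\lambda)$ is injective for some $\lambda\in K^m$, then $a$ has a left inverse over $R_E$.

{\rm (b)} The map $V(R)\to V(R_E)$ is an isomorphism.

{\rm (c)} Each $M_n(R)$ is algebraic over $K$.

{\rm (d)} If $R$ has countable dimension, then $V(R)$ is countable.
\end{lemma}

\begin{proof}
(a) Suppose that $a\xi=0$ for some nonzero $\xi\in P\otimes K[\mathbf t]$. Expand $\xi$ in powers of $\mathbf t-\lambda$. Then $a(\lambda)$ kills the lowest nonzero homogeneous component, a contradiction. So $a$ is injective over the regular ring $R_E$, and hence it splits.

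(b) An equivalence over $R_E$ between idempotent matrices over $R$ can be evaluated at any point of $K^m$ where its denominators do not vanish. This gives injectivity. Now let $e$ be an idempotent matrix over $R_E$, let $e_0:=e(\lambda)$ for a point $\lambda$ where $e$ is defined, and put
\begin{equation}\label{eq:v}
v:=ee_0+(1-e)(1-e_0)=1+(e-e_0)(2e_0-1).
\end{equation}
Then $ev=ve_0$ and $v(\lambda)=1$. After clearing denominators, (a) and its left-right dual show that $v$ is invertible. Thus $[e]=[e_0]$.

(c) For $a\in M_n(R)$, the monic polynomial $t-a$ is a non-zero-divisor in the regular ring $M_n(R_{K(t)})$, and so it is a unit. Hence $(t-a)b=g$ for some $b\in M_n(R)[t]$ and some nonzero $g\in K[t]$. It follows that $g(a)=0$.

(d) Let $w_1,\dots,w_m\in M_n(R)$ and $w:=\sum t_iw_i$. By (c), applied to the $E$-algebra $R_E$, the powers of $w$ span a finite-dimensional $E$-space. They therefore lie in $W\otimes K[\mathbf t]$ for some finite-dimensional $W\subseteq M_n(R)$, and so $w$ is integral over $K[\mathbf t]$. Taking a homogeneous component of an integral equation, we get
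$$w^r+c_1w^{r-1}+\dots+c_r=0,$$
with $c_i\in K[\mathbf t]$ homogeneous of degree $i$. Thus $1+w(\lambda)$ is invertible whenever $1-c_1(\lambda)+c_2(\lambda)-\cdots\ne0$, and this condition defines a Zariski neighborhood of $0$.

In view of \eqref{eq:v}, the class $[e]$ is therefore locally constant, for the Zariski topology, on the set of idempotents in any finite-dimensional subspace of $M_n(R)$. That set is quasi-compact, so it meets only finitely many classes. Countably many such subspaces cover all the $M_n(R)$.
\end{proof}

For an automorphism $\theta$ of a ring $S$, we write $S((z;\theta))$ for the skew Laurent series ring, in which $zs=\theta(s)z$.

\begin{lemma}\label{lem:laurent}
Let $S$ be a regular ring, and let $\theta$ be an automorphism of $S$ acting trivially on $V(S)$. Let $p$ and $q$ be idempotent matrices over $S$, and let $a=qap$ and $b=pbq$ be matrices over $S((z;\theta))$ with $ba=p$. Then $[p]\le[q]$ in $V(S)$. If also $ab=q$, then $[p]=[q]$.
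\end{lemma}

\begin{proof}
Replacing $a$, $b$, $q$ by $z^ka$, $bz^{-k}$, $\theta^k(q)$, we may assume that $a$ has entries in $S[[z;\theta]]$. Choose $r\ge-1$ such that $bz^r$ has entries in $S[[z;\theta]]$. We use induction on $r$. If $r=-1$, then $p=ba$ has zero constant term. So $p=0$ and $a=0$, and both statements hold.

Let $r\ge0$. Since $S$ is regular, there are orthogonal decompositions $p=p_1+p_2$ and $q=q_1+q_2$ over $S$ such that the constant term of $a$ is an isomorphism from $p_1$ to $q_1$ and is zero on $p_2$. Write $a=(a_{ij})$ and $b=(b_{ij})$ accordingly. Then $a_{11}$ is invertible over $S[[z;\theta]]$, and the Schur complement
$$a':=a_{22}-a_{21}a_{11}^{-1}a_{12}$$
has zero constant term. From $ba=p$ we get $b_{22}a'=p_2$, and from $ab=q$, if it holds, we get $a'b_{22}=q_2$. The induction hypothesis applies to $z^{-1}a'$ and $b_{22}z$, with the idempotents $p_2$ and $\theta^{-1}(q_2)$. Since $[p_1]=[q_1]$ and $[\theta^{-1}(q_2)]=[q_2]$, we are done.
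\end{proof}

\begin{theorem}\label{thm:unperf}
If $R$ is a generically regular algebra over any field $K$, then $V(R)$ is a dimension monoid.
\end{theorem}

\begin{proof}
We must show that $V(R)$ is cancellative and unperforated. Since $R_{K(t)}\subseteq R((t))$, Lemma \ref{lem:laurent} shows that $V(R)\to V(R_{K(t)})$ is injective and reflects the preorder. So we may replace $K$ by $K(t)$ and assume that $K$ is infinite.

Let $f\colon P\oplus U\to Q\oplus U$ be an isomorphism of finitely generated projective modules. Let $\pi\colon P\oplus U\to Q\oplus U$ be zero on $P$ and the identity on $U$. By Lemma \ref{lem:special}(c), both $f-\lambda\pi=f(1-\lambda f^{-1}\pi)$ and its corner $f_{22}-\lambda\in\End(U)$ are invertible for all but finitely many $\lambda\in K$. The corresponding Schur complement is an isomorphism $P\to Q$. Thus $V(R)$ is cancellative.

Now assume that $n[P]\le n[Q]$. Choose a split monomorphism $s\colon P^n\to Q^n$, and list its entries as $s_\alpha\colon P\to Q$, for $1\le\alpha\le n^2$. Let $E$ be the rational function field over $K$ in indeterminates
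$$t_{\alpha,r,i}\qquad(1\le\alpha\le n^2,\quad 0\le r<n,\quad i\in\Z/n\Z),$$
and let $\theta$ be the automorphism of order $n$ given by $\theta(t_{\alpha,r,i})=t_{\alpha,r,i+1}$. It extends to the regular ring $S:=R_E$, fixing $R$, and it acts trivially on $V(S)$ by Lemma \ref{lem:special}(b). Put $T:=S((z;\theta))$. The element $\tau:=z^n$ is central in $T$, and $T$ is a free right module over $T_0:=S((\tau))$ with basis $1,z,\dots,z^{n-1}$. Consider the homomorphism of right $T$-modules
$$a:=\sum_{\alpha,r}s_\alpha\,z^r\,t_{\alpha,r,0}\colon P\otimes_RT\longrightarrow Q\otimes_RT ,$$
which makes sense because $z$ and $E$ commute with $R$.

We claim that $a$ has a left inverse. We have $az^i=\sum_{\alpha,r}z^{r+i}s_\alpha t_{\alpha,r,-i}$. Hence, as a $T_0$-linear map, $a$ is the $n\times n$ matrix whose $(k,i)$ entry, for $0\le k,i<n$, is
$$\sum_\alpha t_{\alpha,k-i,-i}\,s_\alpha\quad\text{if } k\ge i,\qquad\qquad \tau\sum_\alpha t_{\alpha,n+k-i,-i}\,s_\alpha\quad\text{if } k<i .$$
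Different entries involve disjoint sets of the indeterminates $t_{\alpha,r,i}$. So there is a specialization in $K$, with $\tau\mapsto1$, that takes this matrix to $s$. By Lemma \ref{lem:special}(a), the matrix has a left inverse over $R_{E(\tau)}\subseteq T_0$. That is, $a$ has a $T_0$-linear left inverse $b_0$. As $E/E^\theta$ is Galois, there is some $c\in E$ with $\sum_{i=0}^{n-1}\theta^i(c)=1$. Define
$$b(\xi):=\sum_{i=0}^{n-1}b_0(\xi z^{-i})\,c\,z^i\qquad(\xi\in Q\otimes_RT).$$
Each summand is $T_0$-linear, because $c$ is central in $T_0$ and $z$ normalizes $T_0$. Moreover, the $i$-th summand depends only on $i$ modulo $n$, whence $b(\xi z)=b(\xi)z$. So $b$ is $T$-linear, and
$$b(a\xi)=\xi\sum_{i=0}^{n-1}z^{-i}cz^i=\xi .$$
This proves the claim.

By Lemma \ref{lem:laurent}, $[P\otimes E]\le[Q\otimes E]$ in $V(S)$. Therefore $[P]\le[Q]$ in $V(R)$, by Lemma \ref{lem:special}(b).
\end{proof}

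We can now state the first main result. Note that an algebra is countably generated if and only if it has countable dimension.

\begin{theorem}\label{thm:countable}
Let $K$ be an uncountable field. A monoid with order-unit is realized by a countably generated regular $K$-algebra if and only if it is a countable dimension monoid.
\end{theorem}

\begin{proof}
Necessity follows from Proposition \ref{prop:small}, Lemma \ref{lem:special}(d) and Theorem \ref{thm:unperf}. For sufficiency, use an ultramatricial algebra.
\end{proof}

Ultramatricial algebras are absolutely regular, so we also obtain a statement valid over all fields.

\begin{corollary}
Over any field, a countable monoid with order-unit is realized by an absolutely regular algebra if and only if it is a dimension monoid. \qed
\end{corollary}

\section{Hiding free generators behind a polynomial identity}\label{sect:step}

This section contains the inductive step for (II) and (III). We begin with the modules on which it rests.

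\begin{construction}\label{constr:N}
Let $n\ge1$. Substitute $y_2y_3,\,y_2^2y_3,\dots,y_2^{2n}y_3$ into the standard polynomial of degree $2n$. The result is a nonzero homogeneous element
$$\gamma=\sum_w\gamma_w\,w\in K\langle y_2,y_3\rangle$$
of some degree $D\ge2$, where $w$ runs over words. By the Amitsur--Levitzki theorem \cite{AL}, $\gamma$ vanishes on square matrices of size at most $n$ over any extension field of $K$.

Let $\widehat\gamma$ be the linear functional on $K\langle y_2,y_3\rangle$ given by $w\mapsto\gamma_w$. Let $N$ be the quotient of $K\langle y_2,y_3\rangle$ by the graded left ideal
$$\{f\mid\widehat\gamma(wf)=0\text{ for all words }w\}.$$
Then $N=N_0\oplus\dots\oplus N_D$, and the following properties are immediate.
\begin{enumerate}
\item $N_0$ and $N_D$ are one-dimensional, with bases $v_0$ and $v_D$ such that $wv_0=\gamma_wv_D$ for all words $w$ of length $D$.
\item $N_{i+1}=y_2N_i+y_3N_i$ for $i<D$.
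\item For $i<D$, no nonzero element of $N_i$ is killed by both $y_2$ and $y_3$.
\end{enumerate}
By (1), if $A_2$ and $A_3$ are endomorphisms of an $F$-space of dimension at most $n$, then
\begin{equation}\label{eq:nilp}
(A_2\otimes y_2+A_3\otimes y_3)^D=0 .
\end{equation}
Indeed, this operator kills everything of positive degree, and it sends $\xi\otimes v_0$ to $\gamma(A_2,A_3)\xi\otimes v_D$.

Given a finite-dimensional $K\langle X\rangle$-module $L$, we make $G:=L\otimes N$ a $K\langle X\rangle$-module by letting $x_\nu$ act as
$$g_\nu:=L_\nu\otimes1+1\otimes y_\nu ,$$
where $y_\nu:=0$ for $\nu\ne2,3$. We put $G_i:=L\otimes N_i$, and we write $G_{<D}$ and $G_{>0}$ for the evident sums of these spaces.
\end{construction}

\begin{lemma}\label{lem:cert}
Let $\ell$ be a pencil from $S$ to $T$ over $F\supseteq K$, and let $(S_0,T_0)$ be a pair attaining the minimum $\rho(\ell)$. Let $L$ be optimal for $\ell$, and form $G$ using an integer $n\ge\dim L\cdot\max(\dim S,\dim T)$. Then there are $F$-linear maps
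$$\sigma\colon T_0\otimes G_0\to S\otimes G_{<D}\qquad\text{and}\qquad \eta\colon T\otimes G\to(S/S_0)\otimes G_D$$
such that $\ell(G)\sigma$ is the inclusion, $\eta\,\ell(G)$ is the canonical projection, and $\eta$ vanishes on $T\otimes G_0$.
\end{lemma}

\begin{proof}
Let $\ell'$ be the pencil from $S_0$ to $T_0$, and $\ell''$ the pencil from $S/S_0$ to $T/T_0$, induced by $\ell$. We have
\begin{align*}
\rank\ell(L)&\le\rank\ell'(L)+\dim (S/S_0)\dim L,\\
\rank\ell(L)&\le\rank\ell''(L)+\dim T_0\dim L .
\end{align*}
So optimality forces $\ell'(L)$ to have a right inverse $f'$, and $\ell''(L)$ to have a left inverse $f''$. Now
$$\ell'(G)(f'\otimes1)=1+Y'\qquad\text{and}\qquad(f''\otimes1)\ell''(G)=1+Y'',$$
where $Y'$ and $Y''$ are operators of the form $A_2\otimes y_2+A_3\otimes y_3$. They raise degrees by one, and their $D$-th powers vanish by \eqref{eq:nilp}.

Let $\sigma$ be the restriction of $(f'\otimes1)\sum_{i<D}(-Y')^i$ to $T_0\otimes G_0$. Let $\eta$ be the composite of the projection onto $(T/T_0)\otimes G$, the map $\sum_{i<D}(-Y'')^i(f''\otimes1)$, and the projection onto degree $D$. These maps have the stated properties, since the two sums invert $1+Y'$ and $1+Y''$ and raise degrees by less than $D$.
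\end{proof}

Next we describe the stages of our direct limits.

\begin{definition}
A \emph{frame} is a finite family $C=(C_i)_{i\in I}$ of $K$-algebras of countable dimension, with a distinguished index $o\in I$ such that $C_o=K$. Let $\calB(C)$ be the additive $K$-category whose objects are the finite direct sums of the symbols $i\in I$, with $\End(i)=C_i$ and $\Hom(i,j)=0$ for $i\ne j$. A morphism of $\calB(C)$ is \emph{scalar} if its entries lie in $K$.

Let $\calA(C)$ be obtained from $\calB(C)$ by freely adjoining six endomorphisms $x_1,\dots,x_6$ of the object $E:=\bigoplus_{i\in I}i$. Thus the endomorphism algebra of $E$ in $\calA(C)$ is the free product of $\prod_iC_i$ and $K\langle X\rangle$ over $K$. Sending the $x_\nu$ to $0$ gives a retraction $\calA(C)\to\calB(C)$. We denote extension of scalars by a subscript $F$.

A morphism $\ell\colon P\to Q$ of $\calA(C)_F$ is \emph{linear} if it is a sum of morphisms of the forms $b$ and $bx_\nu c$, with $b$ and $c$ in $\calB(C)_F$. Deleting all summands of $P$ and $Q$ other than the copies of $o$ leaves a matrix $\ell_0+\sum_\nu\ell_\nu x_\nu^{oo}$. Here $x_\nu^{oo}$ is the $(o,o)$ entry of $x_\nu$, and the $\ell_\nu$ are matrices over $F$. We call $(\ell_0,\dots,\ell_6)$ the \emph{pencil of} $\ell$.
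\end{definition}

By Higman's linearization trick, that is, by repeated use of the fact that $(a+bc)\oplus1$ is associated to $\left(\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right)$, every morphism of $\calA(C)_F$ becomes associated to a linear one after an identity summand is added.

A \emph{multiplicity matrix} from $C$ to a frame $C'=(C'_j)_{j\in I'}$ is a matrix $(m_{ij})$ of nonnegative integers such that $C_i$ is a subalgebra of $C'_j$ whenever $m_{ij}>0$. It defines a functor $\calB(C)\to\calB(C')$ which sends $i$ to $\bigoplus_jK^{m_{ij}}\otimes j$, with $C_i$ acting diagonally. We write $E'$ and $x'_\nu$ for the data of $\calA(C')$.

\begin{proposition}\label{prop:step}
Let $C$ be a frame, let $P$ and $Q$ be objects of $\calA(C)$, let $L$ be a $K\langle X\rangle$-module of finite dimension $d\ge7$, and let $q\ge1$. Then there is an integer $m\ge1$ with the following property. Suppose that $(m_{ij})$ is a multiplicity matrix from $C$ to a frame $C'$, with $|I'|\le q$ and $m_{oj}\ge m$ for all $j\in I'$, and let $c\in\prod_jC'_j$. Then the functor $\calB(C)\to\calB(C')$ extends to a functor $\Phi\colon\calA(C)\to\calA(C')$ such that:

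{\rm (a)} $\Phi$ takes linear morphisms to linear morphisms. It takes a product involving $k$ of the letters $x_\nu$ to a sum of products involving at most $\lceil k/2\rceil$ of the letters $x'_\nu$. It takes the $(i,i)$ entries of the $x_\nu$, for $i\ne o$, into $\calB(C')$.

{\rm (b)} If $F\supseteq K$ is a field, $\ell\colon P\to Q$ is a linear morphism of $\calA(C)_F$, and $L$ is optimal for the pencil of $\ell$, then $\Phi(\ell)$ is associated in $\calA(C')_F$ to a morphism of $\calB(C')_F$.

{\rm (c)} The subalgebra of $\End(\Phi E)$ generated by $\Phi(x_1),\dots,\Phi(x_6)$ contains all scalar endomorphisms of $\Phi E$. It also contains $x'_1,\dots,x'_6$ and $c$, acting on a summand $E'$ of $\Phi E$.
\end{proposition}

\begin{proof}
Let $n\ge1$ be at least $d$ times the number of copies of $o$ in $P\oplus Q$, and form $G=L\otimes N$ as in Construction \ref{constr:N}. Put $m:=\dim G+d+q$, and number the elements of $I'$ as $1,\dots,|I'|$.

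We have $\Phi E=\bigoplus_jH_j\otimes j$, where $H_j:=\bigoplus_iK^{m_{ij}}$. For each $j$, choose a decomposition $K^{m_{oj}}=G\oplus G'_j$, and put $H'_j:=G'_j\oplus\bigoplus_{i\ne o}K^{m_{ij}}$. Thus
$$\Phi E=(G\otimes E')\oplus\bigoplus_jH'_j\otimes j .$$
Choose a basis $h_1,h_2,\dots$ of each $H'_j$, which has at least $d+q$ elements, and a basis $l_1,\dots,l_d$ of $L$. Define endomorphisms $r_1,\dots,r_6$ of $H_j$ as follows. All basis vectors not mentioned, as well as $G_{<D}$, are sent to $0$.
\begin{align*}
r_1&:=0; & r_2&\colon\ h_k\mapsto l_k\otimes v_0,\quad l_k\otimes v_D\mapsto h_k\quad(k\le d);\\
r_3&\colon\ h_j\mapsto h_j; & r_4&\colon\ h_k\mapsto h_{k+1}\quad(k\le d);\\
r_5&\colon\ h_k\mapsto h_{k+1}\quad(k<\dim H'_j); & r_6&\colon\ h_{k+1}\mapsto h_k\quad(k<\dim H'_j).
\end{align*}
We regard each $r_\nu$ as a scalar endomorphism of $\Phi E$. Observe that
\begin{equation}\label{eq:r}
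r_\nu\text{ kills }G_{<D}\otimes E'\text{ and has zero component in }G_{>0}\otimes E' .
\end{equation}
Let $\beta_k\in\End(G)$ send $l_k\otimes v_D$ to $l_k\otimes v_0$, and kill $G_{<D}$ and the other vectors $l_{k'}\otimes v_D$. Set
$$\delta:=\sum_{\nu=1}^6\beta_\nu\otimes x'_\nu+\beta_7\otimes c\ \in\ \End(G\otimes E').$$
Extending endomorphisms of $G\otimes E'$ by zero, we define
$$\Phi(x_1):=g_1\otimes1+\delta,\qquad\qquad\Phi(x_\nu):=g_\nu\otimes1+r_\nu\quad(2\le\nu\le6).$$

(a) The map $\delta$ is linear and is supported on $\Phi(o)$. Moreover, $\delta\,\Phi(b)\,\delta=0$ for all endomorphisms $b$ of $E$ in $\calB(C)$, because $\Phi(b)$ acts on $G\otimes E'$ as an element of $K$ and $\delta^2=0$. So two consecutive letters in a product cannot both contribute a factor $\delta$. All three statements follow.

(b) Let the pencil of $\ell$ go from $S$ to $T$, and take $S_0$, $T_0$, $\sigma$, $\eta$ as in Lemma \ref{lem:cert}. The object $\Phi P$ has the summand $S\otimes G\otimes E'$, with a complement made up of the remaining copies of the $j\in I'$, and similarly for $\Phi Q$ and $T\otimes G\otimes E'$. Images of morphisms of $\calB(C)_F$ are block diagonal with respect to such decompositions. We have
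$$\Phi(\ell)=b+\ell_1\otimes\delta ,$$
where $b$ is the morphism of $\calB(C')_F$ obtained on replacing $\delta$ by $0$. By \eqref{eq:r}, the difference $b-\ell(G)\otimes1$ kills $S\otimes G_{<D}\otimes E'$ and has zero component in $T\otimes G_{>0}\otimes E'$. Tensor $\sigma$ and $\eta$ with the identity of $E'$, and extend $\eta$ by zero. Then $b\sigma$ is the inclusion of $T_0\otimes G_0\otimes E'$ in $\Phi Q$, and $\eta b$ is the projection of $\Phi P$ onto $(S/S_0)\otimes G_D\otimes E'$.

Choose a projection $p$ of $S$ onto $S_0$, and write $\ell_1\otimes\delta=\Delta_1+\Delta_2$, where
$$\Delta_1:=\ell_1p\otimes\delta\qquad\text{and}\qquad\Delta_2:=\ell_1(1-p)\otimes\delta .$$
The map $\Delta_1$ takes values in $T_0\otimes G_0\otimes E'$, so $\Delta_1=bU$ with $U:=\sigma\Delta_1$. Since $\Delta_1\sigma=0$, we have $U^2=0$. The map $\Delta_2$ is the composite of the projection onto $(S/S_0)\otimes G_D\otimes E'$ and a map $\overline\Delta_2$ with values in $T\otimes G_0\otimes E'$. So $\Delta_2=U'b$ with $U':=\overline\Delta_2\eta$. Since $\eta$ vanishes on $T\otimes G_0\otimes E'$, we have $(U')^2=0$ and $U'bU=U'\Delta_1=0$. Consequently
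$$\Phi(\ell)=(1+U')\,b\,(1+U),$$
and both outer factors are invertible.

(c) Let $A\subseteq\prod_j\End_K(H_j)$ be the algebra generated by the scalar morphisms $\Phi(x_2),\dots,\Phi(x_6)$, which we denote simply by $x_2,\dots,x_6$. We show that $A$ is the whole product.

Write the characteristic polynomial of $L_4$ as $t^k\chi(t)$ with $\chi(0)\ne0$. Then $\chi(0)^{-1}x_4^d\chi(x_4)$ vanishes on $G$, and on each $H'_j$ it is the matrix unit sending $h_1$ to $h_{d+1}$. Multiplying on the left by $x_6^d$, we find in $A$ the element $\varepsilon=\sum_j\varepsilon_j$, where $\varepsilon_j$ is the projection of $H_j$ onto $Kh_1$. Further,
$$\varepsilon_j=\varepsilon\,x_6^{j-1}x_3\,x_5^{j-1}\varepsilon\in A .$$
So it suffices to prove that $Ah_1=H_j$ and $h_1^*A=H_j^*$ for each $j$, where $h_1^*$ is the coordinate functional of $h_1$.

The space $Ah_1$ contains $H'_j$, by use of $x_5$, and then it contains $G_0$, by use of $x_2$. For $i<D$ and $\nu=2,3$, the element $x_\nu$ acts on $G_i$ as $L_\nu\otimes1+1\otimes y_\nu$. So property (2) of $N$ shows inductively that $Ah_1$ contains every $G_i$. Dually, $h_1^*A$ contains $(H'_j)^*$, by use of $x_6$, and then it contains $G_D^*$, by use of $x_2$. For $i>0$ and $\varphi\in G_i^*$ we have $\varphi x_\nu=\varphi g_\nu$, by \eqref{eq:r}. So property (3) shows, by downward induction, that $h_1^*A$ contains every $G_i^*$.

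Thus the algebra generated by all six $\Phi(x_\nu)$ contains the scalar endomorphisms, and hence it contains $\delta$. Multiplying $\delta$ on both sides by scalar matrix units gives the $x'_\nu$ and $c$.
\end{proof}

\section{Realization by finitely generated algebras}\label{sect:fg}

We now iterate Proposition \ref{prop:step}.

\begin{construction}\label{constr:limit}
Start with the frame $C^0=(K)$, and let $P_0:=o$. We shall choose frames $C^k$ and functors $\Phi_k\colon\calA(C^k)\to\calA(C^{k+1})$, each obtained from Proposition \ref{prop:step}. Put $P_{k+1}:=\Phi_k(P_k)$, and define
$$R:=\varinjlim\End_{\calA(C^k)}(P_k)\qquad\text{and}\qquad B:=\varinjlim\End_{\calB(C^k)}(P_k).$$
Every index of $C^k$ occurs in $P_k$, since all the multiplicities $m_{oj}$ are positive. So the objects and morphisms of $\calA(C^k)$ give finitely generated projective $R$-modules and maps between them.

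The data $q$, $C'$, $(m_{ij})$ and $c$ in each step will be specified in the two theorems below. Here we specify $P$, $Q$ and $L$. A \emph{task} is a finite-dimensional $K$-space $\Lambda$ of linear morphisms between two objects of some $\calA(C^k)$. For each $k$, choose countably many tasks such that every task at stage $k$ is contained in one of them, and arrange to treat all the chosen tasks, for all $k$, one after another. By Proposition \ref{prop:step}(a), the morphisms in a task remain linear at all later stages.

A task $\Lambda$ is treated as follows. View $\Lambda$ as an affine space, that is, as a $K$-scheme. Each point $\mathfrak p$ of it, with residue field $F$, determines an element $\ell_{\mathfrak p}\in\Lambda\otimes F$. Call $\mathfrak p$ \emph{settled} at a stage $C$ if the image of $\ell_{\mathfrak p}$ in $\calA(C)_F$ is associated to a morphism of $\calB(C)_F$. Settled points stay settled. Let $Z$ be the closure of the set of points that are not settled at the current stage.

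If $Z$ is empty, we make one step with arbitrary $P$, $Q$, $L$ and go on to the next task. Otherwise, choose $\mathfrak p\in Z$ for which the pencil of the current image of $\ell_{\mathfrak p}$ has the largest noncommutative rank, say $\rho$. Choose an optimal module $L$ for this pencil by Corollary \ref{cor:optimal}. The points at which the pencil has rank at least $\rho\dim L$ on $L$ form an open set $O$ containing $\mathfrak p$. By maximality of $\rho$, the module $L$ is optimal at every point of $Z\cap O$. We apply Proposition \ref{prop:step} with this $L$, taking for $P$ and $Q$ the current source and target of $\Lambda$. By part (b), all points of $Z\cap O$ become settled, so $Z$ is replaced by a strictly smaller closed set. Since affine space is Noetherian, the task is finished after finitely many steps.
\end{construction}

\begin{proposition}\label{prop:limit}
Let $F\supseteq K$ be a field such that all the algebras $(C^k_i)_F$ are regular. Then $R_F$ is regular, and the map $V(B_F)\to V(R_F)$ is an isomorphism.
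\end{proposition}

\begin{proof}
Let $a$ be a matrix over $R_F$. It comes from a morphism of some $\calA(C^k)_F$, and so $a\oplus1$ is associated to an element $\ell\in\Lambda\otimes F$, for one of the chosen tasks $\Lambda$. This $F$-valued point of $\Lambda$ is obtained from some $\ell_{\mathfrak p}$ by embedding the residue field of $\mathfrak p$ in $F$. Since $\mathfrak p$ is eventually settled, $a\oplus1$ is associated over $R_F$ to a map induced from the regular ring $B_F$. Hence $a$ is regular, and its cokernel is induced from a finitely generated projective $B_F$-module.

Thus $R_F$ is regular. Taking $a=1-e$ for idempotent matrices $e$, we see that $V(B_F)\to V(R_F)$ is surjective. Finally, if two idempotent matrices over $B_F$ are equivalent over $R_F$, then they are equivalent in some $\calA(C^k)_F$. Applying the retraction, we find that they are equivalent in $\calB(C^k)_F$.
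\end{proof}

\begin{lemma}\label{lem:generation}
Let $R'$ be the subalgebra of $R$ generated by the six letters of $\calA(C^0)$. For every $k$, it contains the images of all endomorphisms of $P_k$ that can be formed from scalar morphisms, the letters of $\calA(C^k)$ and, if $k\ge1$, the element $c$ used to define $\Phi_{k-1}$.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Assume it for $k$, and let $E$ be the sum of the indices of $C^k$, regarded as a summand of $P_k$. Then $R'$ contains the letters of $\calA(C^k)$ acting on $E$. By Proposition \ref{prop:step}(c), it contains all endomorphisms of $\Phi_kE$ of the type required at stage $k+1$. The identity of $P_k$ is a sum of products of scalar morphisms that factor through $E$, and these lie in $R'$. The statement for $P_{k+1}$ follows.
\end{proof}

We are ready to prove (II).

\begin{theorem}\label{thm:fg}
Let $K$ be any field, and let $(M,u)$ be a countable simple dimension monoid with order-unit, with $M\not\cong\Zplus$. Then there is an absolutely regular $K$-algebra $R$, generated by six elements, such that $R_F$ realizes $(M,u)$ for every field $F\supseteq K$.
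\end{theorem}

The excluded case $M\cong\Zplus$ is covered by the matrix algebras $M_n(K)$, which are generated by two elements.

\begin{proof}
Write $(M,u)$ as the limit of a sequence $((\Zplus)^{J_n},u_n)$. Since $M$ is simple, each nonzero element of $M$ is represented, at all sufficiently late stages, by a vector with all coordinates positive.

We first note that for any $x\in M$ and $m\ge1$ there are $a,b\in M$ with
\begin{equation}\label{eq:div}
x=ma+(m+1)b .
\end{equation}
Indeed, $M$ has no irreducible element, since otherwise simplicity, refinement and cancellation would give $M\cong\Zplus$. So a nonzero $x$ is a sum of $m^2$ nonzero elements. It is therefore represented by a vector with all coordinates at least $m^2$, and every such integer is a nonnegative combination of $m$ and $m+1$.

We carry out Construction \ref{constr:limit} with all $C^k_i=K$. At the same time we build compatible homomorphisms $\varphi_k\colon(\Zplus)^{I_k}\to M$, where $I_k$ is the index set of $C^k$, with $\varphi_k(o)\ne0$. Start with $\varphi_0(o):=u$.

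Given $\varphi_k$, factor it through $(\Zplus)^{J_n}$, with $n=n_k$ so large that the image of $o$ has all coordinates positive. Use $q:=2|J_n|$ in Proposition \ref{prop:step}, and let $m$ be the resulting integer. For each $j\in J_n$, write the image of $j$ in $M$ as $ma_j+(m+1)b_j$, by \eqref{eq:div}. Let $I_{k+1}$ consist of two symbols $j'$ and $j''$ for each $j\in J_n$. Put $\varphi_{k+1}(j'):=a_j$ and $\varphi_{k+1}(j''):=b_j$, and distinguish an index with nonzero value. The composite
$$(\Zplus)^{I_k}\longrightarrow(\Zplus)^{J_n}\longrightarrow(\Zplus)^{I_{k+1}},$$
where the second map is $j\mapsto mj'+(m+1)j''$, is a multiplicity matrix whose row $o$ has all entries at least $m$. We use it, with $c:=0$, to define $\Phi_k$.

By increasing $n_{k+1}$, we can arrange that $n_{k+1}>n_k$ and that the composite
$$(\Zplus)^{J_{n_k}}\to(\Zplus)^{I_{k+1}}\to(\Zplus)^{J_{n_{k+1}}}$$
is the given connecting map. Then the two sequences have the same limit, so $B_F$ realizes $(M,u)$ for every $F$. By Proposition \ref{prop:limit}, $R_F$ is regular and realizes $(M,u)$ as well. Since all morphisms of the categories $\calB(C^k)$ are scalar, Lemma \ref{lem:generation} shows that $R$ is generated by six elements.
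\end{proof}

Combining this with Theorem \ref{thm:countable}, we obtain a complete answer for simple algebras.

\begin{corollary}\label{cor:simple}
Let $K$ be an uncountable field. A monoid with order-unit is realized by a finitely generated simple regular $K$-algebra if and only if it is a countable simple dimension monoid. \qed
\end{corollary}

We turn to (III).

\begin{theorem}\label{thm:corner}
Let $K$ be any field, and let $R_0$ be a nonzero regular $K$-algebra of countable dimension. Then $R_0\cong eRe$ for an idempotent $e$ in a regular $K$-algebra $R$ generated by six elements. In particular, $V(R_0)$ is isomorphic to an o-ideal of $V(R)$.
\end{theorem}

\begin{proof}
For $k\ge1$, let $C^k$ have two indices $o$ and $p$, with $C^k_p=R_0$. In each step of Construction \ref{constr:limit}, use $q:=2$ and the multiplicities $m_{oo}=m_{op}=m$, together with $m_{po}=0$ and $m_{pp}=1$ when $k\ge1$. Let $c$ run through a spanning set of $R_0$, placed at the index $p$.

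By Proposition \ref{prop:limit}, $R$ is regular. The connecting functors fix the object $p$ and the algebra $R_0$ of its endomorphisms in $\calB(C^k)$. So Lemma \ref{lem:generation} shows that $R'$ contains $R_0$, acting on a copy of $p$ in $P_k$. It also contains the scalar morphisms and the letters of every stage, and hence $R'=R$.

Let $e$ be the projection of $P_1$ onto one copy of $p$. Then $eRe$ is the direct limit of the algebras $\End_{\calA(C^k)}(p)$, and the retractions show that $R_0$ embeds in it. By Proposition \ref{prop:step}(a), any element of $\End_{\calA(C^k)}(p)$ becomes linear after finitely many steps. It then involves only the $(p,p)$ entries of the letters, and so after one more step it lies in $R_0$. Thus $eRe\cong R_0$.
\end{proof}

\begin{corollary}\label{cor:wild}
Let $K$ be a countable field. A countable monoid with order-unit is realized by a regular $K$-algebra if and only if it is isomorphic to an o-ideal of $V(R)$ for a finitely generated regular $K$-algebra $R$. This holds in particular for the wild monoid $\calM$.
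\end{corollary}

\begin{proof}
Suppose that a regular $K$-algebra realizes a countable monoid $M$. Start with the entries of idempotent matrices representing the elements of $M$, and close up countably many times under the algebra operations, quasi-inverses, and entries of matrices that implement equivalences of idempotents. This gives a countable regular subalgebra realizing $M$, to which Theorem \ref{thm:corner} applies. Conversely, an o-ideal of $V(R)$ with order-unit $[P]$ is realized by the regular algebra $\End_R(P)$. The last statement follows from \cite[Theorem 5.5]{AG}.
\end{proof}

\begin{remark}\label{rem:ideal}
The passage to an o-ideal cannot be avoided, even for dimension monoids. Let $e$ be an idempotent in an algebra $R$ with finitely many generators $a_i$, and let $J$ be the ideal generated by the elements $ea_i(1-e)$ and $(1-e)a_ie$. Since $e$ is central modulo $J$, we have $ReR\cap R(1-e)R=J$, and so this intersection is a finitely generated ideal. If $R$ is regular, it follows that whenever $a+b=[R]$ in $V(R)$, the intersection of the o-ideals generated by $a$ and by $b$ has an order-unit. This fails for the monoid of the ultramatricial algebra of those sequences in $M_2(K)$ that are eventually constant and diagonal.
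\end{remark}

\begin{question}
Which non-simple dimension monoids are realized by finitely generated regular $\C$-algebras?
\end{question}

\section{Relationship with Kurosh's Problem}\label{sect:kurosh}

Regularity over $K(t)$ forces an algebra to be algebraic. Theorem \ref{thm:fg} therefore has the following consequence.

\begin{corollary}\label{cor:kurosh}
Over every field $K$ there are $2^{\aleph_0}$ algebras $R$, no two of them Morita equivalent, with the following properties:
\begin{enumerate}
\item $R$ is generated by six elements and is infinite-dimensional.
\item $R_F$ is simple and unit-regular for every field $F\supseteq K$.
\item $M_n(R_F)$ is algebraic over $F$ for all $n\ge1$ and every field $F\supseteq K$.
\end{enumerate}
\end{corollary}

\begin{proof}
There are $2^{\aleph_0}$ pairwise non-isomorphic non-cyclic subgroups of $\Q$, and their positive cones are countable simple dimension monoids. Apply Theorem \ref{thm:fg} to these. The resulting algebras are pairwise Morita inequivalent because their monoids differ. They are infinite-dimensional because their monoids are not finitely generated. Property (2) holds since $R_F$ is regular and $V(R_F)$ is simple and cancellative. Property (3) follows from the regularity of $R_{F(t)}$, by the proof of Lemma \ref{lem:special}(c), which does not need the field to be infinite.
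\end{proof}

For $K=\C$, this shows that the algebras covered by Theorem \ref{thm:countable} need not be locally finite-dimensional, although their monoids are those of ultramatricial algebras. For a finite prime field, it gives a statement about rings.

\begin{corollary}
For every prime $p$ there is an infinite, simple, unit-regular ring of characteristic $p$ which is generated as a ring by six elements, and in which every element $a$ satisfies $a^r=a^s$ for some integers $r>s\ge1$.
\end{corollary}

\begin{proof}
Take $K=\Z/p\Z$ in Corollary \ref{cor:kurosh}. Each element of $R$ is algebraic over $K$, and so it generates a finite subring.
\end{proof}

\end{document}
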